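# Multiplicity one for unstable min-max hypersurfaces in every dimension

Claude

*Autonomous unpublished manuscript*

## 1. Introduction

Let $(M^{n+1},g)$ be a compact connected Riemannian manifold, possibly with boundary, and let $\omega_k(M,g)$ be its $k$-width.

A *minimal hypersurface* $\Gamma$ is the closure of a smooth embedded hypersurface $\operatorname{Reg}\Gamma$ of locally finite area and zero mean curvature, which meets $\partial M$ orthogonally along its boundary. We require $\operatorname{Sing}\Gamma=\Gamma\setminus\operatorname{Reg}\Gamma$ to be closed and of dimension at most $n-7$. The *components* of $\Gamma$ are the closures of the components of $\operatorname{Reg}\Gamma$. The interior of $\operatorname{Reg}\Gamma$ may touch $\partial M$, but not where $\partial M$ is strictly mean convex. The index is computed with variations compactly supported in $\operatorname{Reg}\Gamma$, away from the touching set.

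### Previous results

* For $3\le n+1\le 7$ and generic $g$, each $\omega_k$ is the area of a two-sided minimal hypersurface of multiplicity one and index at most $k$. This is due to Zhou [Z] for closed $M$ (see also [CM]) and to Sun–Wang–Zhou [SWZ] for $M$ with boundary. Li–Wang [LW] extended the closed case to $n+1=8$.
* For closed $M$ of arbitrary dimension, Y. Li [Li] realized $\omega_k$ so that the components of multiplicity **at least three** are stable. When $\operatorname{Ric}>0$ this gives multiplicity at most two. He stated the expectation that multiplicity two also forces stability, and that the multiplicity is one when $\operatorname{Ric}>0$. The latter was known in all dimensions for $k=1$ [RL, Be].
* For $M$ with boundary and $n+1\ge8$, Bellettini–Li–Parise–Sarnataro [BLPS] proved that a minimal hypersurface exists. I know of no multiplicity bound for the widths in that setting.

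### New results

Throughout, $n\ge3$ and $k\ge1$. There is no upper bound on $n$.

**Theorem A.** *For every $(M,g)$ there are conformal metrics $g_j\to g$ in $C^\infty$ and $g_j$-minimal hypersurfaces $\Gamma_j$, counted with multiplicity one, such that*
$$\mathcal H^n_{g_j}(\Gamma_j)\to\omega_k(M,g),\qquad \operatorname{index}\Gamma_j\le k.$$
*If $\partial M$ is empty or strictly mean convex, then each $\Gamma_j$ is a relative boundary, hence two-sided, and $g_j=g$ on a fixed neighbourhood of $\partial M$.*

**Theorem B.** *Let $\partial M$ be empty or strictly mean convex. There are a $g$-minimal hypersurface $\Gamma$ with components $\Sigma_i$, and positive integers $m_i$, such that*
$$\omega_k(M,g)=\sum_i m_i\mathcal H^n(\Sigma_i),\qquad \sum_i\operatorname{index}\Sigma_i\le k .$$
*Each $\Sigma_i$ either is two-sided with $m_i=1$, or satisfies*
$$\int_{\Sigma_i}\big(|A|^2+\operatorname{Ric}(\nu,\nu)\big)\zeta^2+\int_{\partial\Sigma_i}\mathrm{II}_{\partial M}(\nu,\nu)\zeta^2\le\int_{\Sigma_i}|\nabla\zeta|^2\quad\forall\zeta\in C^1_c(\operatorname{Reg}\Sigma_i).\tag{S}$$
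*In the second case $\Sigma_i$ is stable, and so is its two-sided cover.*

The second alternative cannot be omitted in general [WZ].

**Corollary C.**

1. *If $g$ in Theorem B is bumpy, which is a generic condition, then every component that is unstable or contains no singular point is two-sided and has multiplicity one.*
2. *Suppose $M$ is closed with $\operatorname{Ric}>0$, or $\operatorname{Ric}\ge0$ and $\partial M\neq\emptyset$ is strictly convex. Then $\omega_k$ is the area of a two-sided minimal hypersurface of multiplicity one and index at most $k$. In the closed case it is connected.*
3. *The $k$-width of Gaussian space $\mathbb R^{n+1}$, as defined in [SWZ], is the Gaussian area of a multiplicity one self-shrinker of index at most $k$, with singular set of dimension at most $n-7$.*

These results are new for $n+1\ge8$, apart from the generic closed eight-dimensional case. They confirm both expectations in [Li], and give the free boundary versions. By the Weyl law [LMN], the areas in (2) grow like $k^{1/(n+1)}$.

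For $n\le6$, compactness holds without mean convexity [GWZ], so Theorem A also reproves the main theorem of [SWZ] in dimensions $4$ to $7$.

Two questions are left open. I do not exclude multiplicity on *singular stable* components for generic metrics. For $n\ge7$, I do not prove Theorem B without mean convexity.

### Idea of the proof

We use no prescribed mean curvature theory. If a cycle has surplus sheets at $L^2$-distance $h$ from a smooth graph, a hole can be opened in them at cost $o(h^2)$. This is a measure-theoretic relative of the catenoid estimate [KMN].

We add to the area a penalty of order $h^2$ that vanishes on all relevant minimal hypersurfaces. Differentiating the min-max value, as in Struwe's monotonicity trick and [MNS], shows that the penalty does not change it. The penalty therefore pays for opening the holes. If multiplicity one never occurred, we could repeatedly reduce the area of the *supports* of the critical varifolds by a fixed amount, which is absurd.

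## 2. Conventions and quoted results

Let $\mathcal Z$ be the space of relative mod 2 boundaries $T=\partial\Omega$, where $\Omega\subset M$ has finite perimeter. Only the part in the interior $M^\circ$ is counted. Write $|T|$, $\mu_T$ and $\mathbf M(T)$ for the varifold, measure and mass of $T$. Sets of finite perimeter, with the distance $\operatorname{vol}(\Omega\triangle\Omega')$, doubly cover $\mathcal Z$ with its flat topology.

A *$k$-sweepout* is a map $\Phi:X\to\mathcal Z$, continuous in the flat and varifold topologies, such that the induced double cover of $X$ has $w_1^k\ne0$. Then $\omega_k=\inf_\Phi\max_x\mathbf M(\Phi(x))$.

As in [Li], we take $X$ to be a $k$-dimensional subcomplex of a cubical subdivision of $[0,1]^d$, where $d=2k+1$. This loses nothing, since the $k$-skeleton of any domain embeds in $\mathbb R^d$ as a retract of a cubical neighbourhood. A continuous map uniformly flat-close to a $k$-sweepout induces an isomorphic double cover, so it is a $k$-sweepout.

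Fix a small $\tau>0$ and put $M_s=\{\operatorname{dist}(\cdot,\partial M)>s\}$, with $M_s=M$ if $M$ is closed. A *weight* is a smooth function $\rho$ with $\frac12<\rho<2$, $|\nabla\rho|<1$, and $\rho=1$ outside $M_\tau$. Weights carry the $C^\infty$ topology. Area in the metric $g_\rho=\rho^{2/n}g$ is $P_\rho(T)=\int\rho\,d\mu_T$.

Stationarity refers to vector fields tangent to $\partial M$. A varifold is *regular* in an open set if there it is a sum of the components of a minimal hypersurface with positive integer multiplicities. Cutting off near the singular set shows that a regular $V$ is stationary, and that
$$\delta V(Y)\le0\quad\text{if $Y$ points weakly into $M$ along }\partial M.\tag{1}$$

We use the monotonicity formula, the constancy theorem, Allard's theorem, and the following results.

**Interpolation** ([P], [MN2, §3], [LZ, §4 and Appendix B], [GLWZ, §4]).

* **(I1)** Every sweepout is a uniform limit, in the flat and varifold metrics, of mass-continuous sweepouts.
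* **(I2)** There are $C,\delta_0>0$, depending only on $M$ and $d$, with this property. Suppose a map from the vertices of $X$ to $\mathcal Z$ changes by at most $\delta<\delta_0$ in mass along each edge. Then it has a mass-continuous extension to $X$ with oscillation at most $C\delta$ on each cell.
* **(I3)** Fix a metric, a cycle $T$, a compact set $K$ in an open set $U$, and $L,\delta>0$. Any two sufficiently flat-close cycles of mass at most $L$ that equal $T$ outside $K$ can be joined by a finite sequence of cycles as follows. Each member equals $T$ outside $U$ and has mass at most $L+\delta$, and consecutive members differ by at most $\delta$ in mass.

**(C) Compactness.** Let $U\subset M$ be relatively open and let $g_j\to g$ smoothly. Near $U\cap\partial M$, assume that $g_j=g$ and that $\partial M$ is strictly mean convex. Then $g_j$-minimal hypersurfaces in $U$ with bounded area and index at most $k$ subconverge to a regular varifold of index at most $k$. The supports converge locally in the Hausdorff sense. The convergence is smooth and graphical away from the singular set and at most $k$ further points.

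For stable hypersurfaces this is the local compactness theorem of [SS] in the interior (see [DT, §2.4] for converging metrics) and of [BLPS, Theorem 1.1] at the boundary. Bounded index reduces to that case as in [Sh]: of any $k+1$ disjoint small balls, the hypersurface is stable in one. It follows that limits of regular varifolds under the same bounds are regular.

**Almost minimizing varifolds.** Let $K\subset M$ be compact. A *$\delta$-chain with loss $\ell$* for $(\Omega,\rho)$ in $K$ is a sequence $\Omega=\Omega_0,\dots,\Omega_q$ of sets equal to $\Omega$ outside $K$, with
$$\operatorname{vol}(\Omega_i\triangle\Omega_{i+1})\le\delta,\qquad P_\rho(\partial\Omega_i)\le P_\rho(\partial\Omega)+\ell+\delta .$$
Its *gain* is $P_\rho(\partial\Omega)-P_\rho(\partial\Omega_q)$. We call $(\Omega,\rho)$ *$(\ell,\gamma)$-reducible in $K$* if for every $\delta>0$ there is such a chain with gain at least $\gamma$.

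A pair $(V,\rho)$ is *almost minimizing in $K$* if there are $|\partial\Omega_j|\to V$, $\rho_j\to\rho$ and $\gamma_j\to0$ such that $(\Omega_j,\rho_j)$ is not $(0,\gamma_j)$-reducible in $K$.

**(R) Regularity.** If $V$ is $g_\rho$-stationary and $(V,\rho)$ is almost minimizing in all sufficiently small closed annuli about each point, then $V$ is regular in $M$.

Near $\partial M$ all weights equal $1$, so the hypothesis there is the usual one. Boundary regularity is then [LZ, §5] (see [GLWZ] for mod 2 coefficients), extended to all dimensions in [BLPS].

In the interior, (R) is the theorem of Pitts and Schoen–Simon, except that $\rho_j$ varies. That theorem requires only that $V$ have replacements in small annuli, and that these can be iterated [DT, §3.4]. A replacement in $U$ is a stationary varifold of the same mass that equals $V$ outside $\overline U$ and is regular and stable in $U$. We check that the usual construction provides them.

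By a diagonal choice, one sequence $(\Omega_j,\rho_j,\gamma_j)$ works for closed annuli $K_j$ exhausting a punctured ball. Choose $\delta_j$ so that no $\delta_j$-chain in $K_j$ with loss $0$ gains $\gamma_j$. Let $U$ be an annulus compactly contained in the punctured ball.

The endpoints of $\delta_j$-chains in $\overline U$ with loss $0$ form an $L^1$-compact set. Let $\Omega_j^*$ minimize $P_{\rho_j}$ on this set. Its area is within $\gamma_j$ of that of $\partial\Omega_j$. It minimizes area in small balls of $U$ and is stable in $U$. By concatenation of chains, it is not $(0,\gamma_j)$-reducible in $K_j$.

A limit $V^*$ of $|\partial\Omega_j^*|$ therefore equals $V$ outside $\overline U$ and has the same $g_\rho$-mass. It is almost minimizing in every compact subset of the punctured ball, hence stationary. By Schoen–Simon compactness for converging metrics, it is regular and stable in $U$. The construction can be repeated with $\Omega_j^*$.

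## 3. Opening a hole

Let $Z=B_5\times(-3,3)\subset\mathbb R^n\times\mathbb R$, with coordinates $(x,t)$.

**Lemma 1.** *There are $\varepsilon_0,c_0,C_0>0$, depending only on $n\ge3$, with the following property. Suppose that:*

* *$\Omega_j\to\Omega_\infty$ in $L^1(Z)$, where $\Omega_\infty=\emptyset$ (put $\theta=0$) or $\Omega_\infty=\{t<0\}$ (put $\theta=1$);*
* *$|\partial\Omega_j|\to m|\{t=0\}|$ as varifolds in $Z$, with $m\ge\theta+1$;*
* *$P_j$ is the perimeter in $Z$ for a metric whose area element lies between $1-\varepsilon_0$ and $1+\varepsilon_0$ times the Euclidean one.*

*Put $h_j^2=\int_{B_4\times(-2,2)}t^2\,d\mu_{\partial\Omega_j}$. For large $j$ there is an $L^1$-continuous path $\Omega_j^r$, $0\le r\le1$, which starts at $\Omega_j$, equals $\Omega_j$ outside $B_2\times(-1,1)$, and satisfies*
$$P_j(\Omega_j^r)-P_j(\Omega_j)\le C_0h_j^{2+2/n}-c_0r^n\quad\text{for a.e. }r.$$

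*Proof.* Write $\mu=\mu_{\partial\Omega_j}$, $h=h_j\to0$ and $D=\Omega_j\triangle\Omega_\infty$. Let $(\nu_x,\nu_t)$ be the unit normal of $\Omega_j$. Constants $C$ depend only on $n$.

*Top and bottom.* In each of the two slabs $B_4\times\{\frac12<\pm t<1\}$, the set $D$ has perimeter at most $4h^2$ and volume $o(1)$. By the relative isoperimetric inequality, its volume there is at most $Ch^{2+2/n}$. So we can choose a generic $a\in(\frac12,1)$ for which
$$G=\{x\in B_4:(x,a)\in D\text{ or }(x,-a)\in D\}$$
has measure $b\le Ch^{2+2/n}$.

*Vertical slices.* For a.e. $x$, the slice of $\Omega_j$ in $\{x\}\times(-a,a)$ is a finite union of intervals. Let $J(x)$ be its number of jump points. Let $\varphi(x)$ be the length of the corresponding slice of $D$.

For $x\notin G$ we have $J(x)\ge\theta$. Also, $\varphi(x)$ is at most twice the largest $|t|$ of a jump point, and is zero if there is none. Define $\lambda=(J-\theta)_+\,dx$. For Borel sets $B\subset B_4$, the area formula gives
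$$\mu(B\times(-a,a))\ge\int_BJ\ge\lambda(B)+\theta|B|-b,\qquad \int_{B_4}\varphi^2\le4h^2+4b\le Ch^2.\tag{2}$$

Varifold convergence gives $\int_{B_1}J=\int_{B_1\times(-a,a)}|\nu_t|\,d\mu\to m|B_1|$. Hence $\lambda(B_1)\ge\frac12|B_1|$ for large $j$. It also shows that the measure $\chi(B)=\int_{B\times(-a,a)}|\nu_x|\,d\mu$ satisfies $\chi(B_4)=o(1)$.

*The centre.* For any finite measure $\beta$ on $B_4$ and any $s>0$, the Besicovitch covering theorem gives
$$\lambda\{x\in B_1:\beta(\overline B_r(x))>s\lambda(\overline B_r(x))\text{ for some }r\le1\}\le C\beta(B_4)/s .$$
Apply this to $dx$, $\chi$ and $\varphi^2dx$, with $s$ a large multiple of $\beta(B_4)$. We obtain $x_0\in B_1$ such that, writing $\lambda_r=\lambda(B_r(x_0))$,
$$r^n\le C\lambda_r,\qquad \chi(B_r(x_0))\le o(1)\lambda_r,\qquad\int_{B_r(x_0)}\varphi^2\le Ch^2\lambda_r\qquad(0<r\le1).\tag{3}$$

*The path.* Let $\Omega_j^r$ equal $\Omega_\infty$ in $Z_r=B_r(x_0)\times(-a,a)$ and $\Omega_j$ elsewhere. Let $W_r$ be the area of the part of $D$ on the vertical wall of $Z_r$.

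Apply the divergence theorem on $D\cap Z_r$ to the horizontal field $(x-x_0)/r$. The horizontal faces and $\partial\Omega_\infty$ contribute nothing. For a.e. $r$, (3) and Cauchy–Schwarz give
$$W_r\le\frac nr\int_{B_r(x_0)}\varphi+\chi(B_r(x_0))\le Chr^{n/2-1}\lambda_r^{1/2}+o(1)\lambda_r .$$
Choose $\varepsilon_0\le\frac18$ so small that $2\varepsilon_0|B_r|\le\lambda_r/8$, which is possible by (3). Then (2) gives
$$\begin{aligned}P_j(\Omega_j^r)-P_j(\Omega_j)&\le-(1-\varepsilon_0)(\lambda_r+\theta|B_r|-b)+(1+\varepsilon_0)(\theta|B_r|+2b+W_r)\\&\le-\tfrac34\lambda_r+4b+2W_r\\&\le-\tfrac12\lambda_r+Ch^2r^{n-2}+4b .\end{aligned}$$
By (3) and Young's inequality, this is at most $-c_0r^n+Ch^n+4b$. Finally, $n\ge2+2/n$ because $n\ge3$. ∎

## 4. Min-max with a family of weights

Let $\mathcal U$ be a nonempty compact convex set of weights. Put
$$F_{\mathcal U}(T)=\min_{\rho\in\mathcal U}P_\rho(T),\qquad c(\mathcal U)=\inf_\Phi\max_xF_{\mathcal U}(\Phi(x)).$$
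By convexity and a partition of unity, every sweepout $\Phi$ admits a continuous $\rho:X\to\mathcal U$ with $P_{\rho(x)}(\Phi(x))$ uniformly as close as we like to $F_{\mathcal U}(\Phi(x))$.

Put $\Lambda=5\omega_k$. A *state* is a limit $\xi=(T,V,\rho)$ of triples $(T_j,|T_j|,\rho_j)$ with $\mathbf M(T_j)\le\Lambda$ and $\rho_j\in\mathcal U$. States form a compact metrizable space, on which we fix a metric. They satisfy $\mu_T\le\|V\|$. The energy $E(\xi)=\int\rho\,d\|V\|$ is continuous.

A *minimizing sequence* is a sequence of continuous families $\xi_j(x)=(\Phi_j(x),|\Phi_j(x)|,\rho_j(x))$, with each $\Phi_j$ a $k$-sweepout and $\max E(\xi_j)\to c(\mathcal U)$. Its *critical set* consists of the subsequential limits of states $\xi_j(x_j)$ that have energy $c(\mathcal U)$. This set is compact and nonempty.

Let $\sigma\ge0$ be a continuous function on states. A closed set $\mathcal C$ of states is a *$\sigma$-carrier* if every open $O\supset\mathcal C$ contains the critical set of some minimizing sequence satisfying
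$$\limsup_j\max_x\,(E+\sigma)(\xi_j(x))\le c(\mathcal U).\tag{4}$$
A *carrier* is a $0$-carrier. The empty set is not a carrier.

Put $N=7^d$. A state $(T,V,\rho)$ is *$\sigma$-collapsible* if for every $\kappa>0$ there are compact sets $K_1,\dots,K_N$, a neighbourhood $O$ of the state, and $\gamma>0$ such that:

* $\|V\|(K_a)<\kappa$, and $\operatorname{dist}(K_a,K_b)>\min(\operatorname{diam}K_a,\operatorname{diam}K_b)$ for $a\ne b$;
* whenever $\xi'=(\partial\Omega,|\partial\Omega|,\rho')\in O$, the pair $(\Omega,\rho')$ is $(\sigma(\xi')/N,\gamma)$-reducible in every $K_a$.

The next lemma is Pitts's combinatorial argument [P], localized as in [MN2], with $\sigma$ paying for the losses.

**Lemma 2.** *Let $\mathcal C$ be a $\sigma$-carrier on which $\sigma=0$, and let $\mathcal C'\subset\mathcal C$ be closed. If every state in $\mathcal C\setminus\mathcal C'$ is $\sigma$-collapsible, then $\mathcal C'$ is a carrier.*

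*Proof.* Let $O\supset\mathcal C'$ be open, and choose an open $O_0\supset\mathcal C'$ with $\overline{O_0}\subset O$. Fix a small $\kappa>0$.

Cover $\mathcal C\setminus O_0$ by finitely many open sets $O_i'$ whose closures lie in neighbourhoods $O_i$ as in the definition of collapsibility. We may assume that $\sigma<\kappa$ and $\|V\|(K_a)<\kappa$ throughout $O_i$. Let $\gamma$ be the least of the corresponding gains, and put $O'=\bigcup O_i'$.

Take a sequence satisfying (4) with critical set in $O_0\cup O'$. By (I1), we may assume its sweepouts are mass-continuous. Fix $j$, drop it from the notation, and fix $\delta\ll\min(\kappa,1/j)$.

Subdivide $X$ with a small mesh $h$. Call a vertex *active* if its state lies in some $O_i$, and give it the corresponding list $K_1,\dots,K_N$. Choose $h$ so that:

* $\Phi$ (in mass), $\rho$ (uniformly) and $\sigma$ vary by at most $\delta$ over sup-distance $2h$;
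* every cell containing a point with state in $O'$ has only active vertices.

*Choosing disjoint sets.* Call two vertices neighbours if their sup-distance is at most $3h$. Each vertex has fewer than $N$ neighbours.

Among all sets remaining in the lists of unassigned vertices, take one of least diameter and assign it to its vertex. Delete the sets that meet it from the lists of that vertex's unassigned neighbours. By the distance condition, each such list loses at most one set. Repeating this never empties a list.

Thus every active $v$ receives a set $K(v)$, and neighbours receive disjoint sets. Enlarge these to open sets $U(v)$, still disjoint for neighbours, with $\mu_{\Phi(v)}(U(v))<\kappa$.

*The deformation.* By reducibility and (I3), there are cycles $R_v(0)=0,\dots,R_v(q)$ supported in $U(v)$, with consecutive mass distances at most $\delta$, such that
$$P_{\rho(v)}(\Phi(v)+R_v(i))-P_{\rho(v)}(\Phi(v))\le\sigma(\xi(v))/N+2\delta .$$
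For $i=q$ the left side is at most $-\gamma$. Repeating terms, we use the same $q$ for all $v$. The displayed bound also gives $\mathbf M(R_v(i))\le C\kappa$.

Let $s_v(x)$ be $2-|x-v|_\infty/h$, truncated to $[0,1]$. On the vertices of a subdivision of mesh at most $h/q$, set
$$\Psi(x)=\Phi(x)+\sum_{v\text{ active}}R_v(\lfloor q\,s_v(x)\rfloor).$$
At most $4^d$ terms are nonzero, and their supports are disjoint. Adjacent values of $\Psi$ differ by at most $C\delta$ in mass, so (I2) extends $\Psi$ to $X$. We have $\mathbf M(\Psi-\Phi)\le C\kappa$, so $\Psi$ is a $k$-sweepout.

Changes of area in disjoint sets add, and $4^d/N\le\frac12$. Hence the states $\xi'(x)=(\Psi(x),|\Psi(x)|,\rho(x))$ satisfy
$$E(\xi'(x))\le E(\xi(x))+\tfrac12\sigma(\xi(x))+C\delta-\gamma\mathbf 1_{O'}(\xi(x)).$$

Doing this for each $j$ gives a minimizing sequence. Suppose $E(\xi_j'(x_j))\to c(\mathcal U)$. Then (4) forces $\sigma(\xi_j(x_j))\to0$, $E(\xi_j(x_j))\to c(\mathcal U)$, and $\xi_j(x_j)\notin O'$ for large $j$. So every limit of $\xi_j(x_j)$ lies in $O_0$. If $\kappa$ was chosen small enough, every limit of $\xi'_j(x_j)$ lies in $O$. ∎

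Call a state *tight* if $V$ is $g_\rho$-stationary and its second variation is not negative definite on any $(k+1)$-dimensional space of fields tangent to $\partial M$. This is a closed condition.

Let $\mathcal A(\mathcal U)$ be the set of tight states of energy $c(\mathcal U)$ that satisfy the hypothesis of (R). Let $\mathcal R(\mathcal U)$ be its closure. By (R), varifolds in $\mathcal A(\mathcal U)$ are regular in $M$, with index at most $k$. By (C), those in $\mathcal R(\mathcal U)$ are regular in $M^\circ$, with index at most $k$.

**Lemma 3.** *If $\mathcal C$ is a carrier, then so is $\mathcal C\cap\mathcal R(\mathcal U)$.*

*Proof.* We first show that each non-tight state $\xi$ has a neighbourhood $O_\xi$ with this property: any minimizing sequence can be replaced by one whose critical set lies in the old critical set and misses $O_\xi$. (Compare [MN1, Li].)

We use a continuous function $s$ on states, with values in a small interval $[0,s_0]$, supported near $\xi$ and positive at $\xi$. Put $O_\xi=\{s>0\}$.

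If $V$ is not stationary, choose a field that decreases its area, and flow $\Phi_j(x)$ along it for time $s(\xi_j(x))$. The energy drops by at least $\beta s$ for a fixed $\beta>0$.

Otherwise, let $Y_0,\dots,Y_k$ span a negative space, and let $\phi_v$ be the time-one flow of $\sum v_aY_a$. For states $\xi'$ near $\xi$ and $|v|\le s_0$,
$$E(\phi_v\xi')\le E(\xi')+G(\xi')\cdot v-\beta|v|^2,$$
where $G$ is continuous with values in $\mathbb R^{k+1}$, and $\phi_v$ leaves the weight unchanged. The domain of $\xi_j$ has dimension $k$, so $G\circ\xi_j$ is within $1/j$ of a nowhere zero continuous map $G_j$. Apply $\phi_v$ with $v=-sG_j/|G_j|$.

In both cases the energy changes by at most $1/j-\beta s^2$. So $s\to0$ along any sequence defining a new critical state. This proves the claim.

Let $\mathcal C_0$ be the set of tight states of $\mathcal C$ with energy $c(\mathcal U)$. Given an open $O\supset\mathcal C_0$, cover the compact set $(\mathcal C\cap\{E=c(\mathcal U)\})\setminus O$ by finitely many $O_\xi$. Take a minimizing sequence with critical set in $O\cup\bigcup O_\xi$, and remove the $O_\xi$ in turn. This shows that $\mathcal C_0$ is a carrier.

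A state in $\mathcal C_0\setminus\mathcal R(\mathcal U)$ fails to be almost minimizing in arbitrarily small annuli about some point $p$. By monotonicity, $\|V\|(\{p\})=0$. Taking $N$ such annuli with rapidly decreasing radii shows that the state is $0$-collapsible. Now apply Lemma 2. ∎

## 5. Removing multiplicity

### The penalties

Choose countably many coordinate cylinders $Q_i\cong B_2\times(-2,2)$, $i\ge2$, with closures in $M_\tau$. Choose cutoffs $0\le\eta_i\le1$ supported in $B_1\times(-1,1)$. Call $\Gamma$ *flat in $Q_i$* if $\Gamma\cap Q_i$ is a graph $t=f(x)$ over $B_2$ with $\|f\|_{C^3}<\frac14$.

Using a countable atlas and rational affine maps, we arrange the following. For every smooth hypersurface through a point $p\in M_\tau$, there are arbitrarily small $Q_i$ in which it is flat and for which $\eta_i=1$ near $p$.

For a minimal hypersurface $\Gamma$ in $M_\tau$, put
$$q_{i,\Gamma}=\begin{cases}(t-f(x))^2&\text{if $\Gamma$ is flat in }Q_i,\\1&\text{if }\Gamma\cap Q_i=\emptyset,\\0&\text{otherwise.}\end{cases}$$

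**Lemma 4.** *Let $\mathcal U$ be a compact subset of an open set $\mathcal N$ of weights. There are numbers $c_i>0$ and a compact convex set $\mathcal W^*\subset C^\infty(M)$ of nonnegative functions, with $0\in\mathcal W^*$ and $\mathcal U+\mathcal W^*\subset\mathcal N$, such that*
$$w_\Gamma:=\sum_ic_i\eta_iq_{i,\Gamma}\in\mathcal W^*$$
*whenever $\Gamma$ is $g_\rho$-minimal in $M_\tau$ for some $\rho\in\mathcal U+\mathcal W^*$.*

*Proof.* Let $\|\cdot\|_l$ be the $C^{l,1/2}$ norm. Flatness gives bounds $\|\eta_iq_{i,\Gamma}\|_2\le e_{i,2}$ independent of $\Gamma$.

Suppose the $e_{i,l}$ are defined for all $i$. Choose $c_l>0$ with $c_le_{l,l}\le2^{-l}$, and put $b_l=1+\sum_{i\le l}c_ie_{i,l}$. The minimal graph equation involves only one derivative of $\rho$. So interior Schauder estimates give $e_{i,l+1}\ge e_{i,l}$ such that
$$\|\rho\|_l\le\max_{\mathcal U}\|\cdot\|_l+b_l\quad\Longrightarrow\quad\|\eta_iq_{i,\Gamma}\|_{l+1}\le e_{i,l+1}$$
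for every $g_\rho$-minimal $\Gamma$.

Let $\mathcal W^*$ consist of the $w\ge0$ that vanish outside $M_\tau$ and satisfy $\|w\|_l\le b_l$ for all $l\ge2$. If $\Gamma$ is minimal for a weight in $\mathcal U+\mathcal W^*$, then
$$\|w_\Gamma\|_l\le\sum_{i\le l}c_ie_{i,l}+\sum_{i>l}c_ie_{i,i}\le b_l .$$
Finally, multiply $\mathcal W^*$ and all the $c_i$ by the same small constant, so that $\mathcal U+\mathcal W^*\subset\mathcal N$. ∎

Note that $w_\Gamma$ vanishes on $\Gamma$.

### The induction

**Proposition 5.** *Every nonempty open set $\mathcal N$ of weights contains a compact convex set $\mathcal U$ for which some $(T,V,\rho)\in\mathcal A(\mathcal U)$ has $V=|T|$ in $M_{3\tau}$.*

*Proof.* Suppose not. All sets $\mathcal U$ below are nonempty compact convex subsets of $\mathcal N$.

**Step 0: every $(T,V,\rho)\in\mathcal R(\mathcal U)$ has $V\ne|T|$ in $M_{2\tau}$.**

Approximate the state by $(T_j,V_j,\rho_j)\in\mathcal A(\mathcal U)$. By constancy, $V_j-|T_j|$ is a regular varifold in $M^\circ$. If $V=|T|$ in $M_{2\tau}$, lower semicontinuity of perimeter shows that the mass of $V_j-|T_j|$ tends to zero on compact subsets of $M_{2\tau}$. By monotonicity, it then vanishes in $M_{3\tau}$ for large $j$. This contradicts our assumption.

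We now set up the induction. Put $a(V)=\mathcal H^n(\operatorname{spt}V\cap M_\tau)$. Applying (C) to the supports shows that $a$ is lower semicontinuous on $\mathcal R(\mathcal U)$. So
$$\mathcal R(\mathcal U,\alpha)=\{\xi\in\mathcal R(\mathcal U):a(V)\le\alpha\}$$
is closed. Consider the statement
$$\mathsf P(\alpha):\qquad\text{for every }\mathcal U\subset\mathcal N,\text{ the set }\mathcal R(\mathcal U,\alpha)\text{ is a carrier.}$$
Lemma 3 gives $\mathsf P(\Lambda)$, while $\mathsf P(\alpha)$ is false for $\alpha<0$.

By monotonicity there is $a_0>0$ such that, for every weight, a regular varifold in $M_\tau$ whose support meets $M_{2\tau}$ has mass at least $a_0$. We obtain a contradiction by proving
$$\mathsf P(\alpha)\Longrightarrow\mathsf P(\alpha-a_0).$$

Assume $\mathsf P(\alpha)$, fix $\mathcal U$, and apply Lemma 4. Let $\mathcal K$ be the set of hypersurfaces in $M_\tau$, including the empty one, that are minimal for some weight in $\mathcal U+\mathcal W^*$, have index at most $k$, and have $\mathcal H^n$-measure at most $\alpha$. Let $\mathcal W\subset\mathcal W^*$ be the closed convex hull of $\{w_\Gamma:\Gamma\in\mathcal K\}$. Put
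$$S(V)=\inf_{\Gamma\in\mathcal K}\int w_\Gamma\,d\|V\|=\min_{w\in\mathcal W}\int w\,d\|V\|,\qquad\mathcal U_t=\mathcal U+t\mathcal W\quad(0\le t\le1).$$
Then $S\ge0$ is continuous, $\mathcal U_t\subset\mathcal N$, and $F_{\mathcal U_t}=F_{\mathcal U}+tS$. For a state in $\mathcal R(\mathcal U_t,\alpha)$, the set $\operatorname{spt}V\cap M_\tau$ belongs to $\mathcal K$. Therefore
$$S=0\quad\text{on }\mathcal R(\mathcal U_t,\alpha).\tag{5}$$

**Step 1: $c(t):=c(\mathcal U_t)$ is constant.**

The function $c(t)$ is Lipschitz and nondecreasing. Fix $t<1$ and $\varepsilon>0$. By $\mathsf P(\alpha)$ and (5), some minimizing sequence for $\mathcal U_t$ has its critical set in $\{S<\varepsilon\}$. By compactness there is $\beta>0$ such that, for large $j$,
$$E(\xi_j(x))\ge c(t)-\beta\quad\Longrightarrow\quad S(\xi_j(x))<\varepsilon.$$
Testing $c(t+\delta)$ with these sweepouts gives
$$c(t+\delta)\le\max\{c(t)+\delta\varepsilon,\ c(t)-\beta+\delta\max S\}.$$
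So the upper right derivative of $c$ at $t$ is at most $\varepsilon$. Since $\varepsilon$ was arbitrary, $c$ is constant.

**Step 2: an $S$-carrier for $\mathcal U$.**

Let $\mathcal C$ consist of the states $(T,V,\rho)$, $\rho\in\mathcal U$, such that $(T,V,\rho_1)\in\mathcal R(\mathcal U_1,\alpha)$ for some $\rho_1$. Define $\mathcal C'$ in the same way with $\alpha-a_0$. Both sets are compact, and $S=0$ on $\mathcal C$.

Take a minimizing sequence for $\mathcal U_1$, with sweepouts $\Phi_j$, whose critical set lies in a small neighbourhood of $\mathcal R(\mathcal U_1,\alpha)$. Equip $\Phi_j$ with new continuous weights $\rho_j(x)\in\mathcal U$ that attain $F_{\mathcal U}$ to within $1/j$. Then
$$P_{\rho_j(x)}(\Phi_j(x))+S(|\Phi_j(x)|)\le F_{\mathcal U_1}(\Phi_j(x))+1/j .$$
By Step 1, this sequence satisfies (4) with $\sigma=S$. The same inequality shows that its critical pairs $(T,V)$ are critical pairs of the original sequence. Thus $\mathcal C$ is an $S$-carrier.

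**Step 3: every $\xi=(T,V,\rho)\in\mathcal C\setminus\mathcal C'$ is $S$-collapsible.**

Put $\Gamma=\operatorname{spt}V\cap M_\tau$, so that $\mathcal H^n(\Gamma)>\alpha-a_0$. By Step 0, there is $p\in\operatorname{Reg}\Gamma\cap M_{2\tau}$ near which
$$V=m|\Gamma|,\qquad|T|=\theta|\Gamma|,\qquad\theta\in\{0,1\},\quad m\ge\theta+1 .$$
Choose a small $Q_i\Subset M_{2\tau}$ in this neighbourhood such that $\Gamma$ is flat in $Q_i$ and $\eta_i=1$ near $p$. Take $K_1,\dots,K_N\subset\{\eta_i=1\}$ to be small closed balls about $N$ distinct points of $\Gamma$. They satisfy the first condition for collapsibility.

Suppose the second condition fails for one of these balls, $K$. Then there are states $(\partial\Omega_j,|\partial\Omega_j|,\rho_j)\to\xi$ and positive numbers $\delta_j\to0$ such that, with $S_j=S(|\partial\Omega_j|)\to0$,
$$\text{no $\delta_j$-chain for $(\Omega_j,\rho_j)$ in $K$ with loss $S_j/N$ has gain at least }1/j.\tag{6}$$
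Choose $\Gamma_j\in\mathcal K$ with
$$\int w_{\Gamma_j}\,d\mu_{\partial\Omega_j}\le S_j+\delta_j\to0.\tag{7}$$
Pass to a subsequence along which the weights of the $\Gamma_j$ converge. By (C), we may assume that $|\Gamma_j|\to V'$, where $V'$ is regular in $M_\tau$ and has mass at most $\alpha$.

We claim that $\Gamma\subset\operatorname{spt}V'$. Otherwise some $Q_l$ misses $\Gamma_j$ for all large $j$ and has $\int\eta_l\,d\|V\|>0$. Then $w_{\Gamma_j}\ge c_l\eta_l$, which contradicts (7).

The singular sets are too small to disconnect the regular parts, so $\Gamma$ is a union of components of $\operatorname{spt}V'$. Hence $V'-|\Gamma|$ is regular and has mass less than $a_0$. It therefore vanishes in $M_{2\tau}$.

By Allard's theorem, $\Gamma_j\to\Gamma$ smoothly with a single sheet near $\overline{Q_i}$. Thus $\Gamma_j$ is flat in $Q_i$ for large $j$, with graph functions $f_j\to f$. Now (7) gives
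$$\int_K(t-f_j(x))^2\,d\mu_{\partial\Omega_j}\le(S_j+\delta_j)/c_i .$$

Straighten the graphs by $(x,t)\mapsto(x,t-f_j(x))$. Then apply a fixed affine map preserving $\{t=0\}$, chosen so that the centre of $K$ goes to the origin in the limit and $g_\rho$ is a multiple of the Euclidean metric there. After a large fixed dilation, $Z$ corresponds to a subset of $K$. A constant multiple of the $g_{\rho_j}$-area element is then within $\varepsilon_0$ of the Euclidean one on $Z$. Taking complements if necessary, Lemma 1 applies, with $h_j^2\le C(S_j+\delta_j)$.

Sampling the path of Lemma 1 finely gives a chain in $K$ whose steps have volume at most $\delta_j$. Along it, the area rises by at most
$$C(S_j+\delta_j)^{1+1/n}\le S_j/N+\delta_j$$
for large $j$. Its gain is bounded below by a positive constant independent of $j$. This contradicts (6).

**Conclusion.** By Lemma 2, $\mathcal C'$ is a carrier for $\mathcal U$. By Lemma 3, so is $\mathcal C'\cap\mathcal R(\mathcal U)$. This set is contained in $\mathcal R(\mathcal U,\alpha-a_0)$, which proves $\mathsf P(\alpha-a_0)$. ∎

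## 6. Proofs of the main results

**Lemma 6.** *Suppose no component of $\partial M$ is minimal. For every small $\tau$ there is a neighbourhood $\mathcal N$ of the weight $1$ with this property: if $\rho\in\mathcal N$, then every component of a $g_\rho$-minimal hypersurface with area at most $\Lambda$ and index at most $k$ meets $M_{3\tau}$.*

*Proof.* Let $H$ be the mean curvature of $\partial M$, positive for the Euclidean ball. Put $U=M\setminus\{x\in\partial M:H(x)\le0\}$.

Suppose the lemma fails. Take varifold limits of offending components, first as $\rho\to1$ and then as $\tau\to0$. The resulting varifold $V$ is nonzero by monotonicity. It is stationary, is supported in $\partial M$, and satisfies (1). By (C), applied twice, it is regular in $U$.

Let $u=\operatorname{dist}(\cdot,\partial M)$. Testing with $u\nabla u$ shows that the planes of $V$ are tangent to $\partial M$. By constancy, $V$ is a positive combination of some components of $\partial M$. Testing (1) with $\zeta\nabla u$, $\zeta\ge0$, gives $H\ge0$ on these components. Regularity in $U$ excludes $H>0$ at any of their points. So they are minimal, a contradiction. ∎

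**Proof of Theorem A.** After an arbitrarily small conformal change, no component of $\partial M$ is minimal. This change is unnecessary if $\partial M$ is empty or strictly mean convex.

Take $\tau$ and $\mathcal N$ from Lemma 6, shrink $\mathcal N$ as much as desired, and take $(T,V,\rho)$ from Proposition 5. Every component of $\Gamma=\operatorname{spt}V$ meets $M_{3\tau}$, where $V=|T|$. So all multiplicities equal one. The index is at most $k$. The $g_\rho$-area of $\Gamma$ is $c(\mathcal U)$, which tends to $\omega_k$ as $\mathcal N$ shrinks.

If $\partial M$ is empty or strictly mean convex, there is no touching. Each component of $\operatorname{Reg}\Gamma$ then has connected intersection with $M^\circ$, and constancy gives $T=\Gamma$. ∎

**Proof of Theorem B.** By Theorem A and (C), we may assume $|\Gamma_j|\to\sum m_i|\Sigma_i|$. The limit has mass $\omega_k$ and index at most $k$. The convergence is smooth away from the singular set and a finite set $\mathcal Y$.

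If $m_i=1$, then $\Gamma_j$ is a single two-sided graph along any given loop in $\operatorname{Reg}\Sigma_i\setminus\mathcal Y$, for large $j$. Hence $\Sigma_i$ is two-sided.

If $m_i\ge2$, we use the standard sheet-separation argument [Sh, ACS]. Over compact subsets of the connected manifold $\operatorname{Reg}\Sigma_i\setminus\mathcal Y$, the hypersurface $\Gamma_j$ consists locally of $m_i$ *disjoint* graphs. Let $\varphi_j>0$ be the gap between the outermost two. It does not depend on a choice of normal.

Both graphs are minimal for the same metric $g_j$. So $\varphi_j$ solves a homogeneous linear elliptic equation with an oblique boundary condition, whose coefficients converge to those of the Jacobi problem. Normalize $\varphi_j$ at one point. The Harnack inequality and elliptic estimates give a limit $\varphi>0$ on $\operatorname{Reg}\Sigma_i\setminus\mathcal Y$ with
$$\Delta\varphi+\big(|A|^2+\operatorname{Ric}(\nu,\nu)\big)\varphi=0,\qquad\partial_\eta\varphi=\mathrm{II}_{\partial M}(\nu,\nu)\varphi ,$$
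where $\eta$ is the outward conormal.

Multiplying by $\zeta^2/\varphi$ and integrating gives (S) for $\zeta$ vanishing near $\mathcal Y$. Points have zero capacity, so (S) holds for all $\zeta$. The same argument applies to the lift of $\varphi$ to the two-sided cover. ∎

**Proof of Corollary C.**

(1) Bumpy means that no smooth compact properly embedded minimal hypersurface, and no finite cover of one, has a nonzero Jacobi field. This condition is generic [W1], [ACS, Theorem 9].

By the proof of Theorem B, it remains to exclude $m_i\ge2$ when $\Sigma_i\subset\operatorname{Reg}\Gamma$. Pass to the two-sided cover of a tubular neighbourhood if necessary. Then $\Sigma_i$ is stable and nondegenerate, hence strictly stable.

By the implicit function theorem, for large $j$ a fixed neighbourhood of $\Sigma_i$ is covered by a foliation whose leaves have constant $g_j$-mean curvature and meet $\partial M$ orthogonally. One leaf is minimal, and the mean curvature vectors of the others point strictly towards it. Apply the maximum principle for stationary varifolds [W2, LZ2] to the farthest leaf meeting the nearby part of $\Gamma_j$. It shows that this part lies in the minimal leaf. Hence $m_i=1$.

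(2) The singular set has zero capacity, so we may let $\zeta\to1$ in (S). If $\operatorname{Ric}>0$, this is a contradiction.

In the second case, it shows that $\operatorname{Reg}\Sigma_i$ has no boundary. Then $\Sigma_i$ is stationary for all vector fields, so it misses the strictly convex $\partial M$ [W2]. At a point of $\Sigma_i$ nearest to $\partial M$, a tangent cone lies in a half-space and is thus a hyperplane. That point is regular by [SS]. The second variation of the shortest geodesic to $\partial M$ now gives a contradiction, as in [FL, Lemma 2.2].

So (S) never holds. In the closed case, nearest points of two disjoint pieces of $\Gamma$ would be regular for the same reason. Frankel's argument then shows that $\Gamma$ is connected.

(3) Let $\mathcal G=(4\pi)^{-1}e^{-|x|^2/2n}\delta$. The Gaussian width is $\lim_{R\to\infty}\omega_k(\overline B_R,\mathcal G)$. It is finite, as sweepouts by at most $k$ parallel hyperplanes show.

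Apply Theorem A in $\overline B_R$ to obtain $\Gamma_R$, with metric and area errors tending to zero sufficiently fast as $R\to\infty$. Inequality (1) with $Y=-x$ gives
$$\int_{\Gamma_R}\big(\tfrac12|x|^2-n\big)\,d\mathcal H^n_{\mathcal G}\le1 .$$
So no area escapes to infinity. By (C), a subsequence converges to a regular varifold of index at most $k$ whose mass is the Gaussian width.

As in the proof of Theorem B, a component of multiplicity at least two would satisfy (S) for $\mathcal G$. In Euclidean terms, (S) reads
$$\int\big(|A|^2+\tfrac12\big)\zeta^2e^{-|x|^2/4}\le\int|\nabla\zeta|^2e^{-|x|^2/4}.$$
This fails as $\zeta\to1$. ∎
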